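\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Blow-up for the inertial Ericksen--Leslie model]{Finite-time blow-up of twist waves and pipe flows for the inertial Ericksen--Leslie model of liquid crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nematic liquid crystals, Navier--Stokes equations, wave maps, blow-up}

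\begin{document}

\begin{abstract}
We study the inertial Ericksen--Leslie model with one elastic constant, in which the incompressible Navier--Stokes equations are coupled to a hyperbolic equation for a unit director field. For every positive inertia and every dissipative choice of the Leslie coefficients, we prove that smooth solutions of finite energy can blow up in finite time, both in the plane and in three dimensions with one periodic direction. We also find the speed of the collapse and show that, in three dimensions, the vorticity grows like an explicit multiple of $(T-t)^{-1}$.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to show that smooth solutions of the Ericksen--Leslie equations \cite{Leslie68,Leslie79} can break down in finite time when the inertia of the director is retained. No external force is applied, and the full Leslie stress is kept.

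Our starting point is an idea of De Anna and Zarnescu \cite{DZ}. For the inertial Qian--Sheng model they observed that a hedgehog ansatz turns the divergence of the stress into a gradient. The pressure absorbs it, the fluid stays at rest, and a radial damped wave equation remains. They used this to construct globally smooth \emph{twist waves} in the plane. We apply the same mechanism in the presence of the unit-length constraint, where it produces singularities.

The unknowns are the velocity $v$, the pressure $P$ and the director $n$, which takes values in $\mathbb S^2$. Let $\dot f=(\partial_t+v\cdot\nabla)f$, let $A$ and $\Omega$ be the symmetric and skew parts of the matrix $\nabla v=(\partial_jv_i)$, and let $N=\dot n-\Omega n$. The equations are
\begin{gather}
\dot v+\nabla P=\nabla\cdot\big(\sigma-L\,\nabla n\odot\nabla n\big),\qquad \nabla\cdot v=0,\label{EL1}\\
J\ddot n+\gamma_1N+\gamma_2An=L\Delta n+\Gamma n,\qquad |n|=1.\label{EL2}
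\end{gather}
Here $(\nabla n\odot\nabla n)_{ij}=\partial_in\cdot\partial_jn$, the Lagrange multiplier is $\Gamma=L|\nabla n|^2-J|\dot n|^2+\gamma_2\,n\cdot An$, and
\[
\sigma=\alpha_1(n\cdot An)\,n\otimes n+\alpha_2N\otimes n+\alpha_3n\otimes N+\alpha_4A+\alpha_5An\otimes n+\alpha_6n\otimes An .
\]
We treat two settings.
\begin{itemize}
\item In the \emph{spatial case} the domain is $\R^2\times\T$, with $\T=\R/\mathbb Z$, and all the equations are imposed.
\item In the \emph{planar case} the domain is $\R^2$ and $v=(v_1,v_2,0)$. As is customary (see \cite{HLW}), only the first two components of the momentum equation are imposed.
\end{itemize}
A \emph{smooth solution} on $[0,T)$ is one for which $v$ and $n+e_z$ belong to $C^\infty([0,T);H^\infty)$. Its energy is
\[
E=\frac12\int\big(|v|^2+J|\dot n|^2+L|\nabla n|^2\big)\,dx .
\]

\subsection{Physical aspects}
The inertia $J$ and the elastic constant $L$ are arbitrary positive numbers. The viscosities obey the usual relations, including that of Parodi:
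\begin{equation}\label{parodi}
\gamma_1=\alpha_3-\alpha_2,\qquad \gamma_2=\alpha_6-\alpha_5=\alpha_2+\alpha_3 .
\end{equation}
They imply that the rate of dissipation $\sigma:\nabla v+(\gamma_1N+\gamma_2An)\cdot\dot n$ equals
\[
\cD(n,A,N)=\alpha_1(n\cdot An)^2+\alpha_4|A|^2+(\alpha_5+\alpha_6)|An|^2+2\gamma_2N\cdot An+\gamma_1|N|^2 .
\]
Our only further assumption is that, for some $\nu>0$,
\begin{equation}\label{diss}
\cD(n,A,N)\ge2\nu|A|^2
\end{equation}
for all unit vectors $n$, all $N\perp n$ and all symmetric traceless $A$. This follows from Leslie's inequalities
\[
\alpha_4>0,\quad \gamma_1>0,\quad 2\alpha_1+3\alpha_4+2\alpha_5+2\alpha_6>0,\quad \gamma_1(2\alpha_4+\alpha_5+\alpha_6)>\gamma_2^2 .
\]
No coefficient is required to be large or small.

In cylindrical coordinates $(r,\theta,z)$ our solutions have the form
\begin{equation}\label{ansatz}
v=u(t,r)\,e_z,\qquad n=\sin\phi(t,r)\,e_r+\cos\phi(t,r)\,e_z,
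\end{equation}
with $\phi(t,0)=0$ and $\phi(t,\infty)=\pi$. In the planar case $u\equiv0$, so the solution is a twist wave in the sense of Ericksen \cite{Ericksen}. In the spatial case the rotation of the molecules drives a flow along the axis, which we call a \emph{pipe flow}. It is governed by the two effective viscosities
\begin{equation}\label{gh}
\begin{aligned}
g(\phi)&=\alpha_1\sin^2\phi\cos^2\phi+\frac{\alpha_4}2+\frac{\alpha_5+\alpha_6+\gamma_1}4+\frac{\gamma_2}2\cos2\phi,\\
h(\phi)&=\frac{\gamma_1+\gamma_2\cos2\phi}{2}=\alpha_3\cos^2\phi-\alpha_2\sin^2\phi .
\end{aligned}
\end{equation}
The static profile of least energy is the harmonic map $Q(y)=2\arctan y$, whose energy is $4\pi L$.

\subsection{Main results}
Jiang and Luo \cite{JL} proved local well-posedness for \eqref{EL1}--\eqref{EL2}, and global existence for small data in the presence of damping. Small data without damping are treated in \cite{CW,HJLZ,Wang}. For the simplified model without inertia, singularities were constructed in \cite{HLLW,LLWWZ}.

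Three kinds of blow-up result are known when $J>0$.
\begin{itemize}
\item If the splay and bend constants differ, one-dimensional shear flows develop cusps \cite{CHL,CS}. This effect is quasilinear and is absent from \eqref{EL2}.
\item If $\alpha_2=\alpha_3=0$, the ansatz \eqref{ansatz} decouples. It gives corotational wave maps, whose blow-up is due to Krieger, Schlag and Tataru \cite{KST} and to Rapha\"el and Rodnianski \cite{RR}. Winding numbers $k\ge4$ were treated by Rodnianski and Sterbenz \cite{RS}.
\item Chen, Huang and Xu \cite{CHX} adapted \cite{RS} to a scalar pipe-flow system with one particular set of viscosities and winding number $k\ge4$. This is the work closest to ours.
\end{itemize}
The restriction $k\ge4$ matters, because only $k=1$ is compatible with the vector equations for those viscosities (Remark~\ref{rem:k}). For $k=1$ and the same viscosities, Chen, Huang, Xu and Zhang \cite{CHXZ} built global weak solutions and proved that a harmonic map must bubble off at a first singular time, if there is one. To our knowledge, the existence of such a singularity has remained open. We prove it for all viscosities.

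\begin{theorem}\label{thm1}{\bf [Finite-time blow-up]}
Let $J,L>0$, assume \eqref{parodi} and \eqref{diss}, and let $\varepsilon>0$. In both the planar and the spatial case there are smooth initial data with the following properties.
\begin{itemize}
\item The fields $v$, $n+e_z$ and $\dot n$ are initially supported in $\{r\le\varepsilon\}$, and $E(0)<4\pi L+\varepsilon$.
\item The system \eqref{EL1}--\eqref{EL2} has a unique smooth solution on an interval $[0,T)$ with $T<\varepsilon$. It has the form \eqref{ansatz}, and $\|\nabla n(t)\|_{L^\infty}\to\infty$ as $t\to T$.
\end{itemize}
The second property persists under small perturbations of the data within the class \eqref{ansatz}, in the $H^2\times H^2\times H^1$ topology specified in Section~\ref{sec2}.
\end{theorem}

The singularity is the collapse of one harmonic map onto the axis, and in three dimensions it is passed on to the fluid.

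\begin{theorem}\label{thm2}{\bf [Blow-up rate and growth of the vorticity]}
For each solution of Theorem~\ref{thm1} there is a scale $\lambda(t)>0$ such that, as $t\to T$,
\begin{equation}\label{rate}
\lambda(t)=(T-t)\exp\Big(-(1+o(1))\sqrt{|\log(T-t)|}\Big).
\end{equation}
Moreover $\phi(t,\lambda y)\to Q(y)$ uniformly for bounded $y$, and $(T-t)\phi_t(t,\lambda y)\to\sin Q(y)$ uniformly for $y\ge0$. In the spatial case
\[
(T-t)\,u_r(t,\lambda y)\to-\frac{h(Q(y))}{g(Q(y))}\sin Q(y)\qquad\text{uniformly for }y\ge0,
\]
and therefore
\begin{equation}\label{vort}
\lim_{t\to T}\,(T-t)\|\nabla\times v(t)\|_{L^\infty}=\max_{0\le\vartheta\le\pi}\frac{|h(\vartheta)|\sin\vartheta}{g(\vartheta)} .
\end{equation}
This limit is positive unless $\alpha_2=\alpha_3=0$.
\end{theorem}

The system of \cite{CHXZ} corresponds to $J=L=1$, $g=h=1$ and $\gamma_1=2$. For it the limit in \eqref{vort} is $1$.

The difficulty for $k=1$ is that the scaling mode $\sin Q$ is not square integrable. In \cite{RR} this is handled through an approximate blow-up profile and delicate logarithmic gains. We do not construct an approximate profile. Instead we write the equations exactly in terms of $\phi_t$ and the Bogomol'nyi defect $w=\phi_r-\sin\phi/r$, and we prove a single energy estimate for the time derivatives. It gives $\|\phi_{tt}\|_{L^2}\lesssim\beta^2\lambda$, where $\beta\approx-\lambda'/\lambda$. This bound is not sharp, but it suffices \emph{because} $\sin Q\notin L^2$: the amplitude $\beta$ can be measured with a test function of arbitrarily small $L^2$ norm. The result is the Riccati law $\beta'\approx\beta^2$. The argument is stable enough to accommodate the fluid.

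Several ingredients come from earlier work. The factorization of the linearized operator and the favourable sign in \eqref{sign} go back to \cite{RS,RR}. Nonlinear Bogomol'nyi variables were used for the Chern--Simons--Schr\"odinger equation in \cite{KKO}. The extra regularity of the total shear stress was exploited in \cite{CHL,CHX}. The light-cone functional of Section~\ref{sec4} is related to the functionals of Kim \cite{Kim}. For pure wave maps, \cite{RR,Kim} give finer asymptotics than \eqref{rate}.

\begin{remark}
By finite speed of propagation, the planar solutions with compactly supported data equal $(v,n)=(0,-e_z)$ outside a small disc up to time $T$. They therefore give blow-up on $\T^2$, and in every planar domain with no-slip and constant anchoring conditions. Also, \eqref{ansatz} satisfies $n\cdot(\nabla\times n)=0$. Hence the same fields solve the system with an Oseen--Frank energy having equal splay and bend constants and any twist constant.
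\end{remark}

\noindent{\bf Organization of the paper}

\smallskip
Section~\ref{sec2} derives the reduced equations and their energy law. Section~\ref{sec3} contains the higher-order estimate and the proof of Theorem~\ref{thm1}. Theorem~\ref{thm2} is proved in Section~\ref{sec4}, and Section~\ref{sec5} lists some questions that we leave open. The local theory is in the Appendix.

\medskip
\noindent{\bf Notations and conventions}

\smallskip
We write $(a\otimes b)_{ij}=a_ib_j$, $(\nabla\cdot\sigma)_i=\partial_j\sigma_{ij}$ and $H^\infty=\bigcap_jH^j$. For functions on $(0,\infty)$ we set $\la f_1,f_2\ra=\int_0^\infty f_1f_2\,r\,dr$ and $\|f\|^2=\la f,f\ra$, and likewise in the variable $y$. In all other integrals the measure is displayed. Unless stated otherwise, the constants in $C$, $\lesssim$ and $O(\cdot)$ depend only on the viscosities.

The change of variables $x=\sqrt J\,x'$, $t=Jt'/\sqrt L$ replaces $J$ and $L$ by $1$ and divides the viscosities by $\sqrt L$. It divides the energy per unit length by $L$ and leaves $h/g$ unchanged. The period in $z$ plays no role, so from now on $J=L=1$.

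\section{Twist waves, pipe flows and the energy law}\label{sec2}

Let $m=\cos\phi\,e_r-\sin\phi\,e_z$. For the ansatz \eqref{ansatz}, the field $v$ is divergence free and $v\cdot\nabla$ annihilates $v$, $n$ and $n_t$. Since $\nabla v=u_r\,e_z\otimes e_r$, we find
\begin{gather*}
N=\big(\phi_t+\tfrac12u_r\big)m,\qquad An=\tfrac12u_r(\cos2\phi\;m+\sin2\phi\;n),\qquad \ddot n=\phi_{tt}m-\phi_t^2n,\\
\Delta n=\Big(\phi_{rr}+\frac{\phi_r}r-\frac{\sin2\phi}{2r^2}\Big)m-|\nabla n|^2n .
\end{gather*}
So \eqref{EL2} has only one nontrivial component, the one along $m$.

The tensor $\Pi=\sigma-\nabla n\odot\nabla n$ has no $r\theta$, $\theta r$, $z\theta$ or $\theta z$ entries, and its other cylindrical entries depend only on $(t,r)$. Thus
\[
\nabla\cdot\Pi=\Big(\partial_r\Pi_{rr}+\frac{\Pi_{rr}-\Pi_{\theta\theta}}r\Big)e_r+\frac1r\partial_r(r\Pi_{zr})\,e_z .
\]
The first term is a smooth radial vector field and hence a gradient. As in \cite{DZ}, we let it define $\nabla P$. For the second term, the formulas above give $\Pi_{zr}=g(\phi)u_r+h(\phi)\phi_t$. In the spatial case, \eqref{ansatz} therefore solves \eqref{EL1}--\eqref{EL2} provided that
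\begin{equation}\label{red}
\begin{aligned}
u_t&=\frac1r(r\tau)_r,&\qquad \tau&:=g(\phi)u_r+h(\phi)\phi_t,\\
\phi_{tt}&=\phi_{rr}+\frac{\phi_r}r-\frac{\sin2\phi}{2r^2}+F,& F&:=-\gamma_1\phi_t-h(\phi)u_r .
\end{aligned}
\end{equation}
In the planar case $u\equiv0$ and the first equation is not imposed. This is the same as \eqref{red} with $h$ replaced by $0$ and with $u(0)=0$. We adopt this convention and treat both cases together.

For \eqref{ansatz} one has $\cD=gu_r^2+2hu_r\phi_t+\gamma_1\phi_t^2$ and $2|A|^2=u_r^2$. So \eqref{diss} yields
\begin{equation}\label{form}
g(\phi)X^2+2h(\phi)XY+\gamma_1Y^2\ge\nu X^2\qquad\text{for all }X,Y,\phi\in\R .
\end{equation}
In particular $g\ge\nu$ and $\gamma_1\ge0$, so \eqref{form} remains true when $h$ is replaced by $0$.

\begin{remark}\label{rem:k}
Suppose that $e_r$ is replaced by $(\cos k\theta,\sin k\theta,0)$ in the formula for $n$. The component of \eqref{EL2} along $(-\sin k\theta,\cos k\theta,0)$ then reads
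\[
\alpha_3\,u_r\cos\phi\,\sin\big((k-1)\theta\big)=0 .
\]
For $k\ge2$ and $\alpha_3\neq0$ this is an additional constraint, which the scalar system of \cite{CHX} does not enforce.
\end{remark}

Fix a smooth odd function $\bar\phi$ that equals $\pi$ for $r\ge1$, and put $\Theta=(\phi-\bar\phi)e_r$. We call a triple $(u,\phi,\phi_t)$ \emph{admissible} if $u$, $\Theta$ and $\phi_te_r$ belong to $H^\infty(\R^2)$. The topology in Theorem~\ref{thm1} is that of $H^2\times H^2\times H^1$ for these three fields. By Lemma~\ref{lem:local}, admissible data generate a maximal solution of \eqref{red} on an interval $[0,T^*)$. It defines a smooth solution of \eqref{EL1}--\eqref{EL2}, because $n=(\Phi\sin|\Phi|/|\Phi|,\cos|\Phi|)$ is a smooth function of $\Phi=\phi e_r$.

We now introduce
\[
p=\phi_t,\qquad w=\phi_r-\frac{\sin\phi}r,\qquad \cA=\partial_r-\frac{\cos\phi}r,\qquad \cA^*=-\partial_r-\frac{1+\cos\phi}r .
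\]
The operators $\cA$ and $\cA^*$ are formally adjoint for $\la\cdot,\cdot\ra$. The second equation in \eqref{red} becomes
\begin{equation}\label{pw}
p_t=-D+F,\qquad w_t=\cA p,\qquad\text{where } D:=\cA^*w .
\end{equation}
At the origin $p,\tau=O(r)$ and $w=O(r^2)$. On $r\ge1$ all these functions are square integrable together with their derivatives. Hence no boundary terms arise in the integrations by parts below.

Since $\int_0^\infty\phi_r\sin\phi\,dr=2$, the energy per unit length is
\[
E=4\pi+\pi\big(\|u\|^2+\|p\|^2+\|w\|^2\big).
\]
From \eqref{red}, \eqref{pw} and \eqref{form} we obtain the energy law
\begin{equation}\label{law}
\frac12\frac d{dt}\big(\|u\|^2+\|p\|^2+\|w\|^2\big)=\la F,p\ra-\la\tau,u_r\ra\le-\nu\|u_r\|^2 .
\end{equation}
We shall work with data for which $\|u\|^2+\|p\|^2+\|w\|^2<\delta^2$, with $\delta$ small. Then
\begin{equation}\label{small}
\|u\|,\ \|p\|,\ \|w\|\le\delta\qquad\text{on }[0,T^*).
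\end{equation}

\section{Finite-time blow-up}\label{sec3}

\subsection{Estimates at a fixed time}
Let $\lambda>0$ be a point where $\phi(\lambda)=\pi/2$. We write $y=r/\lambda$ and $Q=Q(y)$, so that
\[
\sin Q=\frac{2y}{1+y^2},\qquad \cos Q=\frac{1-y^2}{1+y^2},\qquad y\,\partial_yQ=\sin Q .
\]
Define
\[
S(r)=\exp\int_\lambda^r\cos\phi(r')\,\frac{dr'}{r'},\qquad \beta=p(\lambda),\qquad q=p-\beta S .
\]
Then $\cA S=0$, $q(\lambda)=0$ and
\begin{equation}\label{Dw}
D=-\frac{(rSw)_r}{rS} .
\end{equation}
The last formula gives the sign on which the main estimate rests:
\begin{equation}\label{sign}
\int_0^\infty S^2wD\,dr=-\int_0^\infty\frac{\partial_r\big[(rSw)^2\big]}{2r^2}\,dr=-\int_0^\infty\frac{S^2w^2}r\,dr\le0 .
\end{equation}
The boundary terms vanish because $S$ is bounded, by part (a) of the next lemma.

\begin{lemma}\label{lem:static}
If $\|w\|\le\delta$ and $\delta$ is small enough, then:
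\begin{itemize}
\item[(a)] $\|\phi-Q\|_{L^\infty}\lesssim\delta$ and $S=(1+O(\delta))\sin Q$;
\item[(b)] $\|q\|_{L^\infty}+\|q/r\|\lesssim\|\cA p\|$;
\item[(c)] $|w|\lesssim\|D\|\sqrt{\log(2+y)}$ and $\|Sw/r\|+\|w\sin\phi/r\|\lesssim\|D\|$;
\item[(d)] $|\phi-Q|\lesssim\lambda\|D\|\,y\,(1+|\log y|)$.
\end{itemize}
\end{lemma}

\begin{proof}
Use the variable $\xi=\log y$, in which $\sin Q=1/\cosh\xi$ and $\partial_\xi\sin Q=\cos Q\sin Q$. Suppose that
\[
f_\xi=cf+\psi,\qquad f|_{\xi=0}=0,\qquad \int_\R|c-\cos Q|\,d\xi\le1 .
\]
For $\xi'$ between $0$ and $\xi$ we have $\cosh\xi'/\cosh\xi\le2e^{-|\xi-\xi'|}$. Variation of constants therefore gives
\begin{equation}\label{kernel}
|f(\xi)|\lesssim\Big|\int_0^\xi e^{-|\xi-\xi'|}|\psi(\xi')|\,d\xi'\Big| .
\end{equation}
By Young's inequality, $\|f\|_{L^\infty(I)}+\|f\|_{L^2(I,d\xi)}\lesssim\|\psi\|_{L^2(I,d\xi)}$ on every interval $I\ni0$.

(a) The difference $\epsilon=\phi-Q$ vanishes at $\xi=0$ and satisfies
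\begin{equation}\label{eps}
\epsilon_\xi=\sin(Q+\epsilon)-\sin Q+rw=\epsilon\cos Q+O(\epsilon^2)+rw .
\end{equation}
Here $\|rw\|_{L^2(d\xi)}=\|w\|\le\delta$. For $I=[-a,a]$, the quantity $X(a)=\|\epsilon\|_{L^\infty(I)}+\|\epsilon\|_{L^2(I,d\xi)}$ thus obeys $X\lesssim\delta+X^2$. It is continuous and $X(0)=0$, so $X(a)\lesssim\delta$ for all $a$. For $0\le\varsigma\le1$ we have
\begin{equation}\label{cos}
|\cos(Q+\varsigma\epsilon)-\cos Q|\le|\epsilon|\sin Q+\epsilon^2 ,
\end{equation}
and the right side has $d\xi$-integral $O(\delta)$. The claim on $S$ follows from
\begin{equation}\label{logS}
\log\frac S{\sin Q}=\int_0^\xi(\cos\phi-\cos Q)\,d\xi' .
\end{equation}

(b) Apply \eqref{kernel} to $q_\xi=q\cos\phi+r\cA p$, and note that $\|q\|_{L^2(d\xi)}=\|q/r\|$.

(c) By \eqref{Dw}, $w=-(rS)^{-1}\int_0^rSD\,r'dr'$. By (a),
\[
\int_0^rS^2r'dr'\lesssim\lambda^2\min\{y^4,\log(2+y)\},\qquad rS\gtrsim\lambda\min\{y^2,1\}.
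\]
The Cauchy--Schwarz inequality gives the pointwise bound, and this implies the bound on $\|Sw/r\|$. Next, an integration by parts gives
\[
\|D\|^2=\|w_r\|^2+2\int_0^\infty(1+\cos\phi)\frac{w^2}r\,dr+\int_0^\infty w^3\sin\phi\,dr .
\]
The second term is at least $\|w\sin\phi/r\|^2$. By Ladyzhenskaya's inequality $\|w^2\|\lesssim\|w\|\|w_r\|$, the third is $O(\delta\|w\sin\phi/r\|\|w_r\|)$. It can therefore be absorbed.

(d) Write \eqref{eps} as $\epsilon_\xi=c\epsilon+rw$ with $c=\int_0^1\cos(Q+\varsigma\epsilon)\,d\varsigma$. By \eqref{cos} we may use \eqref{kernel}. Now insert $|rw|\lesssim\lambda\|D\|\,y\sqrt{\log(2+y)}$.
\end{proof}

The quantities that we shall follow in time are
\[
b=\beta\lambda,\qquad M=\beta^2\lambda,\qquad \cE=\|p_t\|^2+\|w_t\|^2+\|u_t\|^2 .
\]
We also write $\ell=|\log b|$. For a large constant $K$, the bootstrap assumptions are
\begin{equation}\label{boot}
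0<b\le\delta,\qquad M\ge1,\qquad \cE\le K^2M^2 .
\end{equation}
Since $M=b\beta$, they imply
\begin{equation}\label{Mbeta}
1\le M\le\delta\beta .
\end{equation}
The constants in $C$, $\lesssim$ and $O(\cdot)$ do not depend on $K$ in this section. The number $\delta$ is always chosen last.

\begin{lemma}\label{lem:cons}
Assume \eqref{small} and \eqref{boot} at some time, with $\delta$ small in terms of $K$. Then
\begin{gather}
\|F\|\le M,\qquad \|D\|\le2KM,\qquad \|\tau\|_{L^\infty}\le KM,\qquad \lambda\phi_r(\lambda)=1+O(Kb^2),\label{c1}\\
|\cos\phi-\cos Q|\lesssim K^2b^2\ell^2\qquad\text{for }y\le2/b,\label{c2}\\
\|p-\beta\sin Q\|_{L^\infty}\lesssim KM,\qquad \|p\|_{L^\infty}+\|u_r\|_{L^\infty}\lesssim\beta .\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
We have $\la\tau,u_r\ra=-\la u_t,u\ra\le\delta KM$ and $g\ge\nu$. Hence
\[
\|F\|^2\lesssim\|u_r\|^2+\|p\|^2\lesssim\delta KM+\delta^2\lesssim\delta KM^2 .
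\]
This gives the bound on $F$, and then the bound on $D=F-p_t$. From $\tau=r^{-1}\int_0^ru_t\,r'dr'$ we get $|\tau|\le\|u_t\|$. Also $\lambda\phi_r(\lambda)=1+\lambda w(\lambda)$ and $\lambda M=b^2$, so Lemma~\ref{lem:static}(c) completes \eqref{c1}.

By Lemma~\ref{lem:static}(d), $|\phi-Q|\lesssim Kb^2y(1+|\log y|)$. With \eqref{cos} this gives \eqref{c2}. With \eqref{logS} it gives $|S-\sin Q|\lesssim K^2b^2\ell^3\lesssim b$ for $y\le2/b$. For $y\ge2/b$, both $S$ and $\sin Q$ are $O(b)$. So $\beta\|S-\sin Q\|_{L^\infty}\lesssim M$, and the first part of \eqref{c3} follows from Lemma~\ref{lem:static}(b). The second part follows from \eqref{Mbeta} and $u_r=(\tau-hp)/g$.
\end{proof}

\subsection{A priori high-norm estimates}

\begin{proposition}\label{prop}
For every $K_0\ge1$ there is $K>K_0$ such that the following holds for all sufficiently small $\delta$. Consider admissible data and a point $\lambda_0$ with $\phi(0,\lambda_0)=\pi/2$. Suppose that, at $t=0$ and with $\lambda=\lambda_0$,
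\begin{equation}\label{init}
\|u\|^2+\|p\|^2+\|w\|^2<\delta^2,\qquad 0<b<\delta,\qquad M>2,\qquad \cE<K_0^2M^2 .
\end{equation}
Then $T^*<\infty$. There is a smooth function $\lambda$ on $[0,T^*)$, with $\lambda(0)=\lambda_0$ and $\phi(t,\lambda(t))=\pi/2$, for which \eqref{boot} holds. Moreover $\lambda(t)\to0$ as $t\to T^*$, and
\begin{equation}\label{betas}
\tfrac45\le\beta(t)\,(T^*-t)\le\tfrac54 .
\end{equation}
\end{proposition}

\begin{proof}
Whenever \eqref{boot} holds, \eqref{c1} gives $\phi_r(t,\lambda)>0$. By the implicit function theorem, $\lambda$ can then be continued uniquely and smoothly as a root of $\phi(t,\cdot)=\pi/2$, and
\begin{equation}\label{lambda}
\lambda'=-\frac{\beta}{\phi_r(t,\lambda)}=-\beta\lambda\,\big(1+O(Kb^2)\big).
\end{equation}
Let $[0,T)\subset[0,T^*)$ be the largest interval on which this continuation exists and satisfies \eqref{boot}. By \eqref{init}, $T>0$. Steps 1 and 2 take place on $[0,T)$.

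\medskip
\noindent{\bf Step 1: the Riccati law.}
For $Z\in C_c^\infty(0,\infty)$ with $\la\sin Q,Z\ra=1$, set
\[
B_Z(t)=\int_0^\infty p(t,\lambda y)\,Z(y)\,y\,dy .
\]
Differentiating and integrating by parts,
\[
B_Z'=\int_0^\infty p_t(t,\lambda y)\,Z\,y\,dy-\frac{\lambda'}\lambda\int_0^\infty p(t,\lambda y)\,(2Z+yZ')\,y\,dy .
\]
The first term is at most $\lambda^{-1}\|p_t\|\|Z\|\le K\|Z\|\beta^2$ in absolute value. In the second we use \eqref{c3}, \eqref{lambda} and
\[
\la\sin Q,2Z+yZ'\ra=-\la\sin Q\cos Q,Z\ra=1-\la(1+\cos Q)\sin Q,Z\ra=1+O(\|Z\|).
\]
The last equality holds because $(1+\cos Q)\sin Q=4y/(1+y^2)^2$ has finite norm. We obtain
\begin{equation}\label{riccati}
B_Z=\beta\big(1+O_Z(Kb)\big),\qquad B_Z'=\beta^2\big(1+O(K\|Z\|)+O_Z(Kb)\big),
\end{equation}
where only the constants in $O_Z$ depend on $Z$.

Since $\|\sin Q\|=\infty$, the norm of $Z$ can be made as small as we like. Indeed, take $Z=\chi\sin Q/\la\chi\sin Q,\sin Q\ra$, where $0\le\chi\le1$ is a cut-off function equal to $1$ on a large compact subset of $(0,\infty)$. Then $\|Z\|^2\le1/\la\chi\sin Q,\sin Q\ra$.

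Given $K$, we fix $Z$ with $K\|Z\|$ small and $\|Z\|\le\frac14$, and then we take $\delta$ small. Writing $B=B_Z$, we arrange in this way that
\begin{equation}\label{ratios}
\frac B\beta,\qquad \frac{B'}{B^2},\qquad -\frac{\lambda'}{B\lambda}\qquad\text{all lie in }\Big[\frac9{10},\frac{11}{10}\Big].
\end{equation}
In particular $(B^2\lambda)'\ge\frac7{10}B\cdot B^2\lambda$. As $B^2\lambda/M\in[0.81,1.21]$, it follows that
\begin{equation}\label{Mgrow}
M(t)\ge\tfrac23M(0)>\tfrac43,\qquad \int_0^t\beta M^2\,dt'\lesssim M(t)^2 .
\end{equation}
The Cauchy--Schwarz inequality gives $B\lambda\le\|p\|\|Z\|\le\delta/4$, so that
\begin{equation}\label{bsmall}
b\le\delta/2 .
\end{equation}

\medskip
\noindent{\bf Step 2: the energy estimate.}
Both $\partial_t\cA$ and $\partial_t\cA^*$ are multiplication by $p\sin\phi/r$. Differentiating \eqref{pw} we get
\[
p_{tt}=-\cA^*w_t-\frac{\sin\phi}r\,pw+F_t,\qquad w_{tt}=\cA p_t+\frac{\sin\phi}r\,p^2 .
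\]
Together with $\la u_t,u_{tt}\ra=-\la\tau_t,u_{rt}\ra$, this yields
\[
\tfrac12\cE'=\int_0^\infty(p^2w_t-pwp_t)\sin\phi\,dr+\la F_t,p_t\ra-\la\tau_t,u_{rt}\ra .
\]
The term $p^2w_t$ is too large to be estimated directly. We remove it with the correction $\cC=\int_0^\infty p^2w\sin\phi\,dr$, which gives
\begin{equation}\label{identity}
\frac d{dt}\Big(\frac12\cE-\cC\Big)=I_1+I_2+I_3,
\end{equation}
where
\[
I_1=-\int_0^\infty p^3w\cos\phi\,dr,\quad I_2=-3\int_0^\infty pwp_t\sin\phi\,dr,\quad I_3=\la F_t,p_t\ra-\la\tau_t,u_{rt}\ra .
\]
We assume from now on that $\delta K^2\le1$.

By Lemma~\ref{lem:static} and \eqref{c1},
\[
\int_0^\infty p^2|w|\,dr\le2\beta^2\int_0^\infty S^2|w|\,dr+2\|q\|_{L^\infty}\|q/r\|\,\|w\|\lesssim\beta^2\lambda\|D\|+\delta\cE\lesssim KM^2 .
\]
Since $\|p\|_{L^\infty}\lesssim\beta$, this shows that
\begin{equation}\label{I1}
|\cC|\lesssim KM^2,\qquad |I_1|\lesssim K\beta M^2 .
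\end{equation}

In $I_2$ we write $p\sin\phi=\beta S^2+\beta S(\sin\phi-S)+q\sin\phi$. In the contribution of $\beta S^2$ we substitute $p_t=F-D$:
\[
I_2=3\beta\int_0^\infty S^2wD\,dr-3\beta\int_0^\infty S^2wF\,dr-3\int_0^\infty\big[\beta S(\sin\phi-S)+q\sin\phi\big]wp_t\,dr .
\]
The first term is nonpositive by \eqref{sign}. For the others we use Lemma~\ref{lem:static}, which gives in particular $|\sin\phi-S|\lesssim\delta$. Then, by \eqref{c1} and \eqref{Mbeta},
\begin{equation}\label{I2}
\begin{aligned}
I_2&\le C\|D\|\big(\beta\|F\|+\delta\beta\sqrt\cE+\cE\big)\\
&\le C\big(K+\delta K^2+\delta K^3\big)\beta M^2\le CK\beta M^2 .
\end{aligned}
\end{equation}

For $I_3$ we compute
\[
F_t=-\gamma_1p_t-hu_{rt}-h'pu_r,\qquad \tau_t=gu_{rt}+hp_t+g'pu_r+h'p^2 .
\]
The leading terms form the quadratic expression in \eqref{form}, with $X=u_{rt}$ and $Y=p_t$. Therefore
\[
I_3\le-\nu\|u_{rt}\|^2+C\big(\|pu_r\|+\|p^2\|\big)\big(\|p_t\|+\|u_{rt}\|\big)\le C\big(\cE+\|pu_r\|^2+\|p^2\|^2\big).
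\]
By \eqref{c3}, at each point either $|p|\le2\beta\sin Q$ or $|p|\lesssim KM$. Thus $p^2\lesssim\beta^2\sin^2Q+KM|p|$, and so $\|p^2\|\lesssim M+\delta KM\lesssim M$. From $|u_r|\lesssim|\tau|+|p|$ we get $\|pu_r\|\lesssim\|\tau\|_{L^\infty}\|p\|+\|p^2\|\lesssim M$. Using \eqref{Mbeta} once more,
\begin{equation}\label{I3}
I_3\le CK^2M^2\le C\delta K^2\beta M^2\le C\beta M^2 .
\end{equation}

We integrate \eqref{identity} and use \eqref{I1}--\eqref{I3}, \eqref{init} and \eqref{Mgrow}. This gives $\cE(t)\le C(K_0^2+K)M(t)^2$, with $C$ independent of $K$. Choosing $K$ large in terms of $K_0$, we conclude that
\begin{equation}\label{Eimproved}
\cE\le\tfrac12K^2M^2 .
\end{equation}
The constants are thus fixed in the order $K_0$, $K$, $Z$, $\delta$.

\medskip
\noindent{\bf Step 3: conclusion.}
Since $B>0$ and $B'\ge\frac9{10}B^2$, the time $T$ is finite. The function $\lambda$ is decreasing. Suppose that its limit at $T$ is positive. Then $\beta\le\delta/\lambda$ and $M\le\delta^2/\lambda$ are bounded on $[0,T)$. By Lemma~\ref{lem:cons}, so are $\|p\|_{L^\infty}$, $\|u_r\|_{L^\infty}$ and $\|D\|$. We have
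\[
\Delta(\phi e_r)=-\Big(D+\frac{\phi-\sin\phi\cos\phi}{r^2}\Big)e_r .
\]
By Lemma~\ref{lem:static}(a),(d), the function $\phi$ is bounded and $|\phi|\lesssim y(1+|\log y|)$ for $y\le1$. So the last fraction has norm $O(1/\lambda)$. Moreover $\Delta(\bar\phi e_r)\in L^2$, and $\|\Theta\|_{L^2}$ is bounded because $\|p\|\le\delta$. Hence $\|\Theta\|_{H^2}$ is bounded, and Lemma~\ref{lem:local} gives $T<T^*$.

The improved bounds \eqref{Mgrow}, \eqref{bsmall} and \eqref{Eimproved} then hold at $t=T$ by continuity. So $\lambda$ and \eqref{boot} extend beyond $T$, which is a contradiction.

Therefore $\lambda\to0$, and $\beta^2\ge1/\lambda\to\infty$. Since $\beta=p(t,\lambda)$, this forces $T=T^*$. Finally $1/B\to0$, and integrating $(1/B)'\in[-\frac{11}{10},-\frac9{10}]$ from $t$ to $T$ gives \eqref{betas} in view of \eqref{ratios}.
\end{proof}

\subsection{Singular solutions}

\noindent{\bf Proof of Theorem~\ref{thm1}.}

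\smallskip
\noindent{\bf Existence part.}
Let $\chi$ be a smooth cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Take $0<b_0<\frac12$ and $0<\lambda_0<b_0^2/2$. Put $\beta_0=b_0/\lambda_0$ and $M_0=b_0\beta_0>2$. We prescribe $(u,\phi,\phi_t)|_{t=0}=(u_0,\phi_0,\phi_1)$, where
\begin{gather*}
\phi_0=\pi-\chi(\beta_0r)\big(\pi-Q(r/\lambda_0)\big),\qquad \phi_1=\beta_0\,\chi(\beta_0r)\sin Q(r/\lambda_0),\\
u_0(r)=\int_r^\infty\frac{h(\phi_0)}{g(\phi_0)}\,\phi_1\,dr' .
\end{gather*}
These data are admissible, since $\phi_0$ and $\phi_1$ are odd near the origin and $h/g$ is even. They equal $(0,\pi,0)$ for $r\ge2/\beta_0$. We have $\phi_0(\lambda_0)=\pi/2$ and $\phi_1(\lambda_0)=\beta_0$. The choice of $u_0$ makes $\tau$, and hence $u_t$, vanish at $t=0$.

At $t=0$, the functions $w$, $D$ and $\cA p$ are supported in the annulus $1\le\beta_0r\le2$. There
\[
|\partial_r^j(\pi-\phi_0)|\lesssim b_0\beta_0^j,\qquad |\partial_r^j\phi_1|\lesssim b_0\beta_0^{j+1}\qquad(j\le2).
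\]
It follows that, at $t=0$,
\[
\|w\|\lesssim b_0,\qquad \|D\|+\|\cA p\|\lesssim M_0,\qquad \|F\|\lesssim\|p\|\lesssim b_0|\log b_0|^{1/2} .
\]
Poincar\'e's inequality gives $\|u_0\|\lesssim\|p\|/\beta_0$. In particular $\cE(0)<K_0^2M_0^2$, with $K_0$ depending only on the viscosities.

For this $K_0$ we fix $\delta$ as small as Proposition~\ref{prop} and Section~\ref{sec4} require. We then take $b_0$ small, and finally $\lambda_0$ small. In this way \eqref{init} holds, $E(0)<4\pi+\varepsilon$ and $2/\beta_0<\varepsilon$. By Proposition~\ref{prop}, $T=T^*\le5/(4\beta_0)<\varepsilon$. At $r=\lambda$ we have $|\nabla n|\ge\sin\phi/r=1/\lambda\to\infty$.

The conditions \eqref{init} are open in the stated topology. Indeed, convergence in it implies locally uniform convergence of $\phi_0$ and $\phi_1$ on $(0,\infty)$. As $\phi_0'(\lambda_0)>0$, nearby data take the value $\pi/2$ at a nearby point, with a nearby value of $\beta$. The energy and $\|w_t\|$ depend continuously on the data. So do $\|p_t\|$ and $\|u_t\|$, by the Cartesian form \eqref{cart} of the equations and the embeddings $H^1\subset L^4$ and $H^2\subset L^\infty$.

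\smallskip
\noindent{\bf Uniqueness part.}
Let $(v_i,n_i)$, $i=1,2$, be smooth solutions with the same data, with no symmetry assumed. As in \cite{DZ}, we treat the material derivative $\omega_i=(\partial_t+v_i\cdot\nabla)n_i$ as an unknown. Denote differences by a tilde, and put $\cR=|\tilde v|+|\tilde\omega|+|\tilde n|+|\nabla\tilde n|$. On a compact time interval, with constants depending on the two solutions,
\begin{align*}
(\partial_t+v_1\cdot\nabla)\tilde n&=\tilde\omega-\tilde v\cdot\nabla n_2,\\
(\partial_t+v_1\cdot\nabla)\tilde\omega&=\Delta\tilde n+O(\cR+|\nabla\tilde v|),\\
(\partial_t+v_1\cdot\nabla)\tilde v+\nabla\tilde P&=\nabla\cdot\big(\sigma^0+O(\cR)\big)+O(\cR).
\end{align*}
Here $\sigma^0$ is the Leslie stress evaluated at $n=n_1$, $v=\tilde v$ and $\dot n=0$. It satisfies
\[
\sigma^0:\nabla\tilde v=\cD(n_1,\tilde A,-\tilde\Omega n_1)\ge2\nu|\tilde A|^2 ,
\]
and $2\int|\tilde A|^2dx=\int|\nabla\tilde v|^2dx$. Test the three equations with $\tilde n-\Delta\tilde n$, $\tilde\omega$ and $\tilde v$ respectively. The two terms $\int\tilde\omega\cdot\Delta\tilde n\,dx$ cancel. For $\Psi=\|\tilde n\|_{H^1}^2+\|\tilde\omega\|_{L^2}^2+\|\tilde v\|_{L^2}^2$ we obtain
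\[
\Psi'+2\nu\|\nabla\tilde v\|_{L^2}^2\le C\Psi+C\Psi^{1/2}\|\nabla\tilde v\|_{L^2} .
\]
Young's inequality and Gronwall's lemma give $\Psi\equiv0$. \hfill$\square$

\section{Blow-up rate}\label{sec4}

\noindent{\bf Proof of Theorem~\ref{thm2}.}
We consider a solution as in Proposition~\ref{prop}, and write $T=T^*$ and $s=T-t$. Constants may now depend on $K$, and $\delta$ is small in terms of $K$. By \eqref{betas}, $\lambda/s$ is comparable to $b$, and $b/s$ is comparable to $M$. The backward light cone $r\le s$ lies in the region $y\le2/b$. There, by Lemmas~\ref{lem:static} and~\ref{lem:cons},
\begin{equation}\label{cone}
\begin{gathered}
p=\beta\sin Q+O(M),\qquad |w|\lesssim M\ell^{1/2},\\
|\cos\phi-\cos Q|\lesssim b^2\ell^2,\qquad |F|\lesssim\beta\sin Q+M .
\end{gathered}
\end{equation}

\medskip
\noindent{\bf Step 1: an identity on the light cone.}
Let
\[
\Sigma=\frac{y^2}{1+y^2},\qquad d\mu=\frac{s\,dr}{\sqrt{s^2-r^2}}\ \text{ on }(0,s),\qquad \cG(t)=\int\Sigma\Big(p+\frac rs\,w\Big)d\mu .
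\]
Note that $r\Sigma_r=\Sigma(1+\cos Q)=\frac12\sin^2Q$ and $\Sigma_t=-(\lambda'/\lambda)\,r\Sigma_r$. By \eqref{pw}, the functions $\hat p=\Sigma p$ and $\hat w=\Sigma w$ satisfy
\[
\hat p_t=\hat w_r+f_1,\qquad \hat w_t=\hat p_r+\frac{\hat p}r+f_2,
\]
where
\begin{align*}
f_1&=-\frac{\lambda'}{2\lambda}\,p\sin^2Q+\Sigma(\cos\phi-\cos Q)\frac wr+\Sigma F,\\
f_2&=-\frac{\lambda'}{2\lambda}\,w\sin^2Q-\frac pr\sin^2Q-\Sigma(\cos\phi-\cos Q)\frac pr .
\end{align*}
The substitution $r=s\sin\vartheta$ gives $\cG=s\int_0^{\pi/2}(\hat p+\hat w\sin\vartheta)(t,s\sin\vartheta)\,d\vartheta$. When we differentiate in $t$, the terms containing $\hat p$ and $\hat p_r$ cancel, and
\[
\cG'=\int_0^{\pi/2}\big(s\hat w_r\cos^2\vartheta-\hat w\sin\vartheta\big)d\vartheta+\int\Big(f_1+\frac rsf_2\Big)d\mu .
\]
The first integrand is $\partial_\vartheta(\hat w\cos\vartheta)$, and $\hat w(t,0)=0$. Hence
\begin{equation}\label{Gprime}
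\cG'=\int\Big(f_1+\frac rsf_2\Big)d\mu .
\end{equation}

\medskip
\noindent{\bf Step 2: the size of $\cG$ and $\cG'$.}
On $(0,s/2)$ we have $d\mu=(1+O(r^2/s^2))\,dr$. On $(s/2,s)$ we have $\sin Q\lesssim b$, and the total mass of $\mu$ is $\pi s/2$. Since $\int_0^\infty\sin^3Q\,dy=2$ and $\Sigma/r=\sin Q/(2\lambda)$, it follows that
\begin{gather*}
\int\sin^3Q\,d\mu=2\lambda(1+O(b)),\qquad \int\sin^2Q\,d\mu\lesssim\lambda,\\
\int\Sigma\sin Q\,d\mu=2\lambda\ell+O(\lambda),\qquad \int\sin Q\,d\mu\lesssim\lambda\ell,\qquad \int\frac\Sigma r\,d\mu\lesssim\ell .
\end{gather*}
With \eqref{cone} we get at once
\begin{equation}\label{G}
\cG=2b\ell+O(b\ell^{1/2}).
\end{equation}
We next use \eqref{cone} and \eqref{lambda} in \eqref{Gprime}. The three terms of $f_1$ contribute
\[
M+O(Mb),\qquad O(Mb^2\ell^{7/2}),\qquad O(b\ell).
\]
The three terms of $f_2$ contribute
\[
O(Mb\ell^{1/2}),\qquad -\frac{2b}s+O(Mb),\qquad O(Mb^2\ell^3).
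\]
Since $M\ge1$, every error is $O(Mb\ell)$. Thus
\begin{equation}\label{Glaw}
\cG'=\frac bs\,\big(\beta s-2+O(b\ell)\big).
\end{equation}

\medskip
\noindent{\bf Step 3: $b\to0$ and $\beta s\to1$.}
For small $\delta$, the relations \eqref{G}, \eqref{Glaw} and \eqref{betas} give $b\ell\le\cG\le3b\ell$ and $\cG'\le-b/(2s)$. So $\cG$ is positive and decreasing, and $\int_0^Tb\,s^{-1}dt<\infty$. The latter forces $\liminf_{t\to T}b=0$. By monotonicity $\cG\to0$, and hence $b\to0$.

Now apply \eqref{riccati} with an arbitrary normalized $Z$. As $t\to T$,
\[
B_Z=(1+o(1))\beta\to\infty,\qquad (1/B_Z)'=-1+O(\|Z\|)+o(1).
\]
Integrating up to $T$ gives $\limsup_{t\to T}|(\beta s)^{-1}-1|\lesssim\|Z\|$. Since $\|Z\|$ is arbitrarily small, $\beta s\to1$.

\medskip
\noindent{\bf Step 4: the asymptotics.}
We now know that
\[
\cG=(2+o(1))\,b\ell,\qquad \log\cG=-(1+o(1))\,\ell,\qquad \cG'=-(1+o(1))\,\frac bs .
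\]
Therefore
\[
\frac d{dt}(\log\cG)^2=\frac{1+o(1)}s ,
\]
and so $\ell^2=(1+o(1))|\log s|$. As $\lambda=b/\beta=(1+o(1))\,s\,e^{-\ell}$, this is \eqref{rate}.

Lemma~\ref{lem:static}(d) and \eqref{c3} give
\[
|\phi-Q|\lesssim b^2y(1+|\log y|),\qquad \|p/\beta-\sin Q\|_{L^\infty}\lesssim b .
\]
These are the stated limits for $\phi$ and $\phi_t$. Finally, by \eqref{c1},
\[
\frac{u_r}\beta=\frac{\tau-h(\phi)p}{\beta g(\phi)}=-\frac{h(\phi)}{g(\phi)}\sin Q+O(b).
\]
The function $\phi-Q$ is bounded and tends to $0$ uniformly for bounded $y$, while $\sin Q$ vanishes at infinity. So we may replace $\phi$ by $Q$ at the cost of a uniform $o(1)$. Since $|\nabla\times v|=|u_r|$, we obtain \eqref{vort}. By \eqref{gh}, $h$ vanishes identically only when $\alpha_2=\alpha_3=0$. \hfill$\square$

\section{Some open problems}\label{sec5}

\begin{itemize}
\item {\bf Finite energy in $\R^3$.} Our three-dimensional solutions do not depend on $z$. Localizing them along the axis creates a radial flow, and the stress is then no longer a gradient. We do not know whether the singularity survives.

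\smallskip
\item {\bf Perturbations without symmetry.} Our stability statement holds within the class \eqref{ansatz} only. For wave maps, a rotation of the bubble is expected to be destabilizing (see the discussion in \cite{Kim}). The effect of the fluid on this mode is not understood.

\smallskip
\item {\bf Different splay and bend constants.} In this case the collapse of a bubble competes with the formation of cusps \cite{CHL,CS}. One would like to know which occurs first.

\smallskip
\item {\bf The exact rate.} For wave maps, Kim \cite{Kim} proved that $\lambda$ is asymptotic to $2e^{-1}(T-t)e^{-\sqrt{|\log(T-t)|}}$. It is natural to ask whether the viscosities alter this constant.
\end{itemize}

\section*{Appendix}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{theorem}{0}
\setcounter{equation}{0}

\begin{lemma}\label{lem:local}
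For admissible data, \eqref{red} has a unique maximal solution with $u,\Theta\in C^\infty([0,T^*);H^\infty(\R^2))$. If $T^*<\infty$, then $\|\Theta\|_{H^2}+\|\phi_t\|_{L^\infty}+\|u_r\|_{L^\infty}$ is unbounded on $[0,T^*)$.
\end{lemma}

\begin{proof}
For $\Phi=\phi e_r$, the matrix $(\nabla\cdot\Phi)I-\nabla\Phi$ maps $\Phi$ to $(\phi/r)\Phi$. Put $\kappa(\Phi)=(|\Phi|-\sin|\Phi|\cos|\Phi|)/|\Phi|^3$. The functions $\kappa(\Phi)$, $g(|\Phi|)$ and $h(|\Phi|)$ are smooth on $\R^2$, and \eqref{red} takes the form
\begin{equation}\label{cart}
\begin{aligned}
u_t&=\nabla\cdot\big(g(|\Phi|)\nabla u+h(|\Phi|)\Phi_t\big),\\
\Phi_{tt}-\Delta\Phi&=\kappa(\Phi)\big((\nabla\cdot\Phi)I-\nabla\Phi\big)^2\Phi-\gamma_1\Phi_t-h(|\Phi|)\nabla u .
\end{aligned}
\end{equation}
This system has no singular coefficients and is covariant under $O(2)$. We solve it without symmetry; by uniqueness the symmetry of the data is preserved.

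In terms of $\Theta=\Phi-\bar\phi e_r$, the second equation reads
\[
\Theta_{tt}-\Delta\Theta=f(x)+\mathcal N(x,\Theta,\nabla\Theta)-\gamma_1\Theta_t-h\nabla u .
\]
Here $f\in C_c^\infty$, because $\phi\equiv\pi$ is a static solution. The function $\mathcal N$ is smooth, vanishes when $(\Theta,\nabla\Theta)=0$, and is a polynomial of degree two in $\nabla\Theta$. Its coefficients and all their derivatives are bounded in $x$, locally uniformly in $\Theta$.

Fix an integer $j\ge3$ and $t_0\le1$, and let $\Theta$ range over a ball of $C([0,t_0];H^{j+1})\cap C^1([0,t_0];H^j)$. The first equation in \eqref{cart} is linear and uniformly parabolic in $u$. By the $H^j$ energy estimate, its solution lies in $C([0,t_0];H^j)\cap L^2(0,t_0;H^{j+1})$ and is a Lipschitz function of $\Theta$, uniformly in $t_0$. The right side of the wave equation is therefore a bounded Lipschitz map from the ball into $L^2(0,t_0;H^j)$. Duhamel's formula gains a factor $t_0^{1/2}$, so the contraction principle gives a unique local solution.

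Let $Y_j=1+\|u\|_{H^j}^2+\|\Theta_t\|_{H^j}^2+\|\Theta\|_{H^{j+1}}^2$. We apply Moser's product, composition and commutator inequalities to \eqref{cart}, and absorb $\|\nabla u\|_{H^j}$ using $g\ge\nu$. This gives
\[
Y_j'\le C\big(1+\|\nabla\Theta\|_{L^\infty}^2+\|\Theta_t\|_{L^\infty}^2+\|\nabla u\|_{L^\infty}^2\big)Y_j ,
\]
with $C$ depending on $j$ and on a bound for $\|\Theta\|_{L^\infty}$. The bracket is controlled by $Y_3$, so the existence time does not depend on $j$. Smoothness in time follows from the equations.

Finally, the Brezis--Gallou\"et inequality \cite{BG} states that, on $\R^2$,
\[
\|\psi\|_{L^\infty}^2\le C\big(1+\|\psi\|_{H^1}^2\big)\log\big(e+\|\psi\|_{H^2}\big).
\]
We apply it to $\psi=\nabla\Theta$. If the quantity in the statement is bounded, we obtain $Y_3'\le CY_3\log(e+Y_3)$. Then $Y_3$ stays bounded on bounded intervals, and the solution can be continued.
\end{proof}

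\end{document}
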